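# Random singlet scaling in antiferromagnetic Heisenberg chains with strong bond alternation and quenched disorder: a proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $S=1/2$ antiferromagnetic Heisenberg chains with strong bond disorder, including the random parity model of ${\rm CuCl}_{2x}{\rm Br}_{2(1-x)}(\gamma\text{-pic})_2$ at any concentration $0<x<1$ and sufficiently strong alternation. Working with the full Hamiltonian, without any decimation approximation, we prove that the logarithm of the gap scales as $\sqrt L$. We obtain the joint limit law of the spin gaps, and we show that the susceptibility is asymptotic to $\sigma^2/(4T\ln^2T)$, where $\sigma$ is the constant that sets the scale of the gap distribution.

**Keywords:** random Heisenberg chain, random singlet phase, activated scaling, low-temperature susceptibility, loop representation, stable polynomials

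## 1. Introduction

Quenched disorder can change the low-energy physics of a quantum chain completely. The standard example is
$$H=\sum_{i=1}^{L-1}2J_i\,\mathbf S_i\cdot\mathbf S_{i+1},\qquad J_i>0. \tag{1}$$
Fisher [2] analysed it with the strong disorder renormalization group (SDRG) of Ma, Dasgupta and Hu [1]. When even and odd bonds are statistically equivalent, he found a random singlet phase, with gap and susceptibility
$$-\ln\Delta\sim L^{1/2},\qquad \chi(T)\sim \frac1{T\ln^2T}. \tag{2}$$
The same method gives the gap distribution, which Fisher and Young [3] computed for the transverse-field Ising chain.

These predictions have been tested numerically for eq. (1), for example by quantum Monte Carlo [4]. Exact confirmations of the SDRG picture concern models that reduce to free fermions or to $2\times2$ transfer matrices [5–7]. For the interacting chain (1), the errors of successive decimations have to our knowledge never been controlled, and eq. (2) has not been proved at any disorder strength.

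The question arises concretely for ${\rm CuCl}_{2x}{\rm Br}_{2(1-x)}(\gamma\text{-pic})_2$, in which bond-alternating clusters are interrupted by bonds containing bromine. Hida [8] introduced models for this compound and studied them by the density matrix renormalization group. Lin, Rieger and Iglói [9] treated longer chains by numerical SDRG. Both works found random singlet scaling when different clusters have independent parities.

## 2. Theoretical Model

In the *random parity model* [8,9] the bonds are independently of type Cl–Cl, Cl–Br or Br–Br, with probabilities $x^2$, $2x(1-x)$ and $(1-x)^2$. The last two types have strengths $J'$ and $J''$. In each maximal run of Cl–Cl bonds the strengths alternate between $J$ and $\alpha J$, and a fair coin decides which comes first.

We treat the larger class
$$J_i=\bar J_i\,\alpha^{\xi_i},\qquad 0<j_0\le\bar J_i\le1,\quad 0\le\xi_i\le1. \tag{3}$$
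Here $(\bar J_i,\xi_i)$ is a stationary sequence whose law does not depend on $\alpha$. We make two assumptions.

* **Mixing.** Conditioning on the variables up to $i$ changes the probability of any event beyond $i+g$ by at most $Ce^{-g/C}$.
* **Nondegeneracy.** $s^2=\lim_{L\to\infty} L^{-1}{\rm Var}\sum_{i\le L}(-1)^i\xi_i$ is positive.

Independent bonds with nonconstant $\xi_i$ qualify. So does the random parity model, in suitable energy units. A single bond containing Br decouples its two sides, and summing the covariances gives $s^2=\frac{x^2}4\big[1-x^2+\frac{1+x^2}{1-x^2}\big]$.

For a function $w$ on an interval, define the upward truncated variation
$$G[w](\gamma)=\sup\sum_j\big(w(y_j)-w(x_j)-\gamma\big),$$
where the supremum runs over finite, possibly empty, families $x_1\le y_1\le x_2\le\cdots$. For standard Brownian motion $B$ on $[0,1]$ this function is convex with integer slopes, so that $G[B](\gamma)=\sum_k(\gamma_k-\gamma)_+$ with $\gamma_1\ge\gamma_2\ge\cdots$. Let $E_S$ be the lowest energy in the sector $S^z_{\rm tot}=S$.

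**Theorem.** *There is $\alpha_0>0$ such that for each $0<\alpha<\alpha_0$ the following holds with a constant $\sigma=\sigma(\alpha)>0$.*

*(i) As $L\to\infty$ through even values, the variables $-\ln(E_k-E_0)/(\sigma\sqrt L)$, $k=1,2,\dots$, converge jointly in law to $\gamma_1,\gamma_2,\dots$. The spectral gap is $\Delta=E_1-E_0$, and for $y>0$*
$$\lim_{L\to\infty}{\rm Prob}\Big(\frac{-\ln\Delta}{\sigma\sqrt L}\le y\Big)=\frac4\pi\sum_{j\ge0}\frac{(-1)^j}{2j+1}\,e^{-(2j+1)^2\pi^2/8y^2}. \tag{4}$$

*(ii) Let $\chi(T)$ be any limit point, as $L\to\infty$, of $[\langle (S^z_{\rm tot})^2\rangle]_{\rm av}/(LT)$. Then*
$$\lim_{T\to0}\,T\ln^2T\;\chi(T)=\sigma^2/4. \tag{5}$$

*(iii) $\sigma/(s\,|\ln\alpha|)\to1$ as $\alpha\to0$.*

Our approach differs from refs. [2,9] in that no spin is eliminated. We define a potential from the exact spectra of subchains and show that it is almost additive. It therefore converges to Brownian motion, and we show that its rises determine the spectrum. The picture of such a landscape comes from the SDRG [2,3]. What is new is its construction for the interacting Hamiltonian.

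## 3. Analytical results

Logarithms are now in base 2. Put $D=\log(1/\alpha j_0)$, so that $2^{-D}\le J_i\le1$. Sections 3.1–3.4 are deterministic. In them, chains have at most $N$ sites, $n=N+D$ is large, $\lambda=\log n$, and $C,c$ denote absolute positive constants. We omit integer parts.

### 3.1 Analytical method

The chain $(a,b)$ consists of the sites $a+1,\dots,b$. For integer $\Gamma$ set
$$K_{ab}(\Gamma)=\max\{2S:\ E_S-E_{\min}\le2^{-\Gamma}\}.$$
For chains of even length define
$$\Phi_{ab}(\Gamma)=\tfrac12\sum_{\Gamma'\ge\Gamma}K_{ab}(\Gamma')=\sum_{k\ge1}\big(\lfloor-\log(E_k-E_0)\rfloor+1-\Gamma\big)_+ . \tag{6}$$
For even $a,b$, the potential difference is $V_{ab}=\Phi_{ab}(0)-\Phi_{a+1,b+1}(0)$.

**Loops.** After a sublattice rotation, $H=-\sum J_ie_i$ up to a constant, where $e_i=(|{\uparrow\downarrow}\rangle+|{\downarrow\uparrow}\rangle)(\langle{\uparrow\downarrow}|+\langle{\downarrow\uparrow}|)$. Products of the $e_i$ are planar Temperley–Lieb diagrams, with a factor 2 for each closed loop. Thus $e^{-tH}$ is a nonnegative combination of diagrams. Inequalities between such combinations are meant coefficientwise.

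Call the space-time region between sites $i$ and $i+1$ *strip $i$*, and colour it black for even $i$ and white for odd $i$. The operator $e_i$ cuts strip $i$ and joins its two neighbours. The black regions form a random-cluster model with cluster weight 4, and the white regions form its dual [10]. Given everything else, $e_i$ occurs at a rate between $J_i/2$ and $2J_i$. Setting $J_i=0$ wires strip $i$ and splits the chain. A chain of even length takes the colour of its outer strips, and all statements hold with the colours exchanged.

We use the FKG inequality, the domain Markov property and monotonicity in boundary conditions [11], discretizing time where necessary. They give the following standard *exploration coupling*. Let the edge weights of $\mu^+$ be at least those of $\mu^-$, and let $\mathcal X$ be a set of black vertices meeting every edge where they differ. Reveal the black clusters of $\mathcal X$ in $\omega^+$ first. This yields $\omega^-\le\omega^+$, with agreement outside those clusters. Dually, one can reveal white clusters in $\omega^-$.

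At inverse temperature $\beta$, let $W$ count the loops that wind around the time circle. Each carries $S^z=\pm1/2$ independently, and the other loops carry zero. Hence, with $\Pi=e^{i\pi S^z_{\rm tot}}$,
$$P_\beta(W\ge2S)=e^{-\beta(E_S-E_{\min})+O(N)},\quad \langle (S^z_{\rm tot})^2\rangle=\tfrac14\langle W\rangle,\quad P_\beta(W=0)=\langle\Pi\rangle. \tag{7}$$

For a black chain $(a,b)$ and time extent $2^\Gamma$ we need three black crossing probabilities:

* $p_{ab}=P(W=0)$, for a left–right crossing with periodic time;
* $q_{ab}=2^{-f_{ab}}$, for a left–right crossing of the rectangle whose sides are wired together and whose top and bottom are free;
* $2^{-\kappa_{ab}}$, for connecting the two bottom corners of $[a,b]\times[0,2^\Gamma]$ when all four sides are free.

FKG and monotonicity show that $f$ and $\kappa$ are nonincreasing in $\Gamma$, and that
$$q\le4p,\qquad f_{ab}+f_{bc}\le f_{ac}\le\kappa_{ac}\le\kappa_{ab}+\kappa_{bc},\qquad \kappa_{ab}\le CD(b-a). \tag{8}$$

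**Lemma 1.** *(a) Removing an end site changes $K$ by at most 1. Removing an even number of sites from one end does not increase $K$. Passing to any subchain increases $K$ by at most 2.*

*(b) Suppose the black strips can be grouped into $M$ intervals, with $\kappa_{xy}(\Gamma)\le h$ for $x,y$ in the same interval. Then $K(\Gamma+h+C\lambda)\le2M$. If the chain is black and $M=1$, then $K(\Gamma+h+C\lambda)=0$.*

*Proof.* (a) Wire an inner strip $a'$ and explore its cluster. All winding loops of $(a',b)$ except the first are then loops of $(a,b)$, so $W_{a'b}\le W_{ab}+1$. If $a'-a$ is even, parity removes the 1. Exploring from strip $a$ instead gives $W_{ab}\le W_{a+1,b}+1$. Now let $\beta\to\infty$ in eq. (7).

(b) Reveal the configuration upwards in time, and count the black clusters of the slab $[0,t]$ that join its bottom to its top. This number never increases. If it exceeds $M$, two such clusters meet time $t$ in the same interval. Whatever the past, they merge within a further time $2^\Gamma$ with probability at least $2^{-h}$.

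So each slab of height $CN2^{\Gamma+h}$ has at most $M$ such clusters, and at most $2M$ through-lines, with conditional probability at least $1/2$. In a black chain, a single such cluster contains both outer strips and leaves no through-line. Each winding loop gives a through-line in every slab, so eq. (7) completes the proof. ∎

In particular $|K_{ab}-K_{a+1,b+1}|\le2$, which gives
$$V_{ab}>\Gamma\Rightarrow K_{ab}(\Gamma)\ge2,\qquad V_{ab}<-\Gamma\Rightarrow K_{a+1,b+1}(\Gamma)\ge2,\qquad |V_{ab}|\le CD(b-a). \tag{9}$$

**Stable polynomials.** Identify the state whose up spins form the set $I$ with the monomial $x^I=\prod_{i\in I}x_i$. A polynomial is *stable* if it has no zero with all variables in the open upper half-plane. We use three facts about multiaffine polynomials.

1. An operator preserves stability, also in the presence of further variables, if it maps $\prod_i(x_i+u_i)$ to a stable polynomial [12].
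2. A real stable $F$ obeys $\partial_yF\,\partial_zF\ge F\,\partial_y\partial_zF$ at all real points [13].
3. If $F$ is stable with nonnegative coefficients, then the probability measures on subsets defined by two consecutive nonzero homogeneous parts are stochastically ordered by inclusion [14, Theorem 4.19].

For $1+te_i$, the polynomial in fact 1 is $(x+u)(y+v)+t(x+y)(u+v)$. It has nonnegative coefficients and Hessian eigenvalues $2+2t,-2t,-2,0$. Exactly one of these is positive, so it is stable [15]. By the Trotter formula, $e^{-tH}$ preserves stability, and the ground states of all sectors are stable. This is a form of the Lee–Yang property [16]. Related gap and concavity results appear in refs. [17–19].

Let $Q^-=\sum_i\partial_i$ and let $Q^+$ be its adjoint, so that $\|Q^\pm\|\le N$. By fact 1, $e^{Q^\pm}$ also preserve stability. Write $|\psi|$ for the sum of the coefficients of $\psi$, and $\hat\psi=\psi/|\psi|$. For consecutive homogeneous parts $\psi,\psi'$, a monotone coupling from fact 3 gives, entrywise,
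$$\hat\psi\le Q^-\hat\psi',\qquad \hat\psi'\le Q^+\hat\psi,\qquad\text{and hence}\qquad N^{-1}\le\|\hat\psi\|/\|\hat\psi'\|\le N. \tag{10}$$

**Lemma 2.** *(a) The gap within sector $S$ is at least $g/2$, where $g=E_{S+1}+E_{S-1}-2E_S$. In particular an even chain has $\Delta=E_1-E_0$.*

*(b) If a white chain has $K(\Gamma)\ge2$, then its rectangle of height $2^\Gamma$, with free boundary for black, has a black vertical crossing with probability at least $cN^{-4}$.*

*Proof.* (a) Let $I$ lie in sector $S-1$, and let $i,j\notin I$. Apply $e^{-t(H-E_S)}$ to $x^I(y+x_i)(z+x_j)$, and write the result as $yzF_0+zF_i+yF_j+F_{ij}$. By fact 2, $F_iF_j-F_0F_{ij}\ge0$ at real points. Moreover $F_0F_{ij}=O(e^{-tg})$ as $t\to\infty$.

The discriminant in any variable $x_k$ is nonpositive, so $F_i\partial_kF_j-F_j\partial_kF_i=O(e^{-tg/2})$ on $[1,2]^N$. Both $F_i$ and $F_j$ converge to positive multiples of the Perron vector. They are therefore proportional up to $O(e^{-tg/2})$. Exchanges of this kind connect all basis states of the sector, so $e^{-t(H-E_S)}$ has rank one there up to the same error. For the last claim take $S=0$, a sector which meets every multiplet.

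(b) Let $t=2^\Gamma$ and $X=e^{-tH}$. The rectangle has partition function $\langle d|X|d\rangle$, where $d$ is the nearest-neighbour dimer state, which is stable. Let $1_S$ be the sum of the basis states of sector $S$, and let $\Omega_1$ be the ground state of sector 1. Then
$$\frac{\langle d|Q^-XQ^+|d\rangle}{\langle d|X|d\rangle}\ge\frac{|XQ^+d|}{|Xd|}\ge\frac{|X1_1|}{|X1_0|}\ge\frac{|X\Omega_1|}{|XQ^-\Omega_1|}\ge\frac{e^{-t(E_1-E_0)}}{N^2}.$$
The first step is eq. (10) for $Xe^{Q^+}d$, paired with $d$. The next two are eq. (10) for $X\prod(1+x_i)$, paired with $d$ and with $\Omega_1$. The last is the norm comparison for $Xe^{Q^-}\Omega_1$.

The two insertions on the left must lie on one loop, which forces a vertical crossing. So the left side is at most $N^2$ times the crossing probability. ∎

**Lemma 3.** *Let $a,b,\ell$ be even. Suppose every interval of length $\ell$ in $[a,b]$ contains a white chain with $K(\Gamma)\ge2$, and that $\kappa_{xy}(\Gamma)\le h$ whenever $y-x\le2\ell$. Then $\kappa_{ab}(\Gamma)\le f_{ab}(\Gamma)+2h+C\lambda$.*

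*Proof.* For $b-a\le4\ell$ use eq. (8). Otherwise choose white chains $Z_1,Z_2$ in the first two intervals of length $\ell$, and $Z_3,Z_4$ in the last two. Condition on the outermost black vertical crossings of $Z_1$ and $Z_4$. By Lemma 2(b) and monotonicity, a black path joins $Z_1$ to $Z_4$ with probability at least $cN^{-8}q_{ab}$.

By FKG we may also require vertical crossings of $Z_2$ and $Z_3$, and paths from $(a,0)$ to $(a+2\ell,0)$ and from $(b-2\ell,0)$ to $(b,0)$. Together these paths connect the two corners. ∎

### 3.2 Low-energy subspace

Fix $2\le M\le N+2$. Put $\Lambda=C_1M\lambda$, with $C_1$ large, and $\varepsilon=2^{-\Lambda}$. A scale $\Gamma$ is *quiet* for a chain if $K$ is constant on $[\Gamma-\Lambda,\Gamma+\Lambda]$.

Consider a black chain and an interval $[\Gamma_1,\Gamma_2]$ of quiet scales on which $K=2m\le M$. Let $\tau$ be the power of 2 with $16N\le2^{\Gamma_1}/\tau<32N$, and put $X(t)=e^{-t(H-E_m)}$. For $t\le2^{\Gamma_2+1}$ we have $1\le\|X(t)\|\le1+O(\varepsilon)$.

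We call errors of size $2^{-n^6+O(n^3)}$ *negligible*, and write $\simeq$ and $\gtrsim$ for relations that hold up to them. All entries of a normalized sector ground state exceed $2^{-Cn^3}$. Indeed, an adjacent exchange changes an entry by a factor of at most $2N2^D$, and $N^2$ exchanges connect any two configurations.

A *link state* $u$ is a planar diagram from $K$ spins to the chain in which all $K$ lines pass through.

**Lemma 4.** *There is $Y=\sum_uy_uu$, with $y_u\ge0$, such that the following holds for $\tau\le t\le2^{\Gamma_2+1}$.*

*(a) $X(t)\gtrsim YY^\dagger$ and $X(t)Y\ge Y$. The operator $Y^\dagger X(t)Y$ is the identity plus nonnegative diagrams of total coefficient $O(\varepsilon)$.*

*(b) There is a spectral subspace $\mathcal L$ of dimension $2^K$ on which $X(t)=1+O(\varepsilon)$, and off which $X(t)\simeq0$. On $\mathcal L$ we have $\|Y^\dagger\psi\|\ge\|\psi\|/2$.*

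*(c) $P_\beta(W=K)=1-O(\varepsilon)$ for $2^{\Gamma_1}\le\beta\le2^{\Gamma_2+1}$.*

*Proof.* (a) Let $t\ge\tau_0=\tau/n^7$. By quietness and Lemma 2(a), $X(t)\simeq0$ in the sectors $|S|>m$, and $X(t)\simeq|\Omega\rangle\langle\Omega|$ in sector $m$, where $\Omega$ is the normalized ground state of that sector. Every diagram with more than $K$ through-lines has a nonzero entry in sector $m+1$, so its coefficient is negligible.

The part of $X(t)$ with exactly $K$ through-lines has the form $\sum w_t(u,v)\,uv^\dagger$. Let $\Uparrow$ denote $K$ up spins. Assign to $u$ the configuration with down spins exactly at the right ends of its arcs. The other configurations in $u{\Uparrow}$ have a smaller sum of partial magnetizations. Hence the vectors $u{\Uparrow}$ form a unitriangular system with $O(N^2)$ levels, whose inverse has norm $2^{O(N^3)}$.

It follows that $w_t(u,v)\simeq y_uy_v$, where $\Omega=\sum y_uu{\Uparrow}$. Letting $t\to\infty$ shows that $y_u\ge0$. Thus
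$$X(t)\simeq YY^\dagger+R,$$
where $R\ge0$ consists of diagrams with fewer than $K$ through-lines. The identity $X(t)\Omega=\Omega$ gives $X(t)Y\ge Y$.

Entrywise domination gives $\|Y\|^2\le1+O(\varepsilon)$. For $0\le t\le 2^{\Gamma_2+1}$, the identity diagram has coefficient $\langle\Omega|X(t)|\Omega\rangle=1$ in $Y^\dagger X(t)Y$. The remaining part is symmetric and nonnegative, so it has norm $O(\varepsilon)$. Testing it on the constant vector bounds its total coefficient.

(b) Take $X=X(\tau_0)$ and the corresponding $R$. Let $I$ lie in sector $m-j\ge0$, and choose $I'\supset I$ in sector $m$. Apply eq. (10) $j$ times to $X[x^I\prod_{i\in I'\setminus I}(1+x_i)]$. Since $Xx^{I'}/\|Xx^{I'}\|\simeq\Omega$, we obtain
$$Xx^I\le N^j\,\|Xx^I\|\,\varphi,\qquad \varphi\simeq(Q^-)^j\Omega, \tag{11}$$
with $\varphi$ independent of $I$. Pairing eq. (11) with $Xx^I$ and summing the squares gives $\sum_I\|Xx^I\|^2\le N^{2j}\|X\varphi\|^2\le CN^{4j}$.

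Inserting raising and lowering operators never increases the weight of a loop configuration. Hence $\|R\varphi\|^2$ is at most $N^{2j}$ times the total coefficient of $Y^\dagger R^2Y$, up to a negligible error. That coefficient is $O(\varepsilon)$ by (a), because the identity does not occur in $Y^\dagger R^2Y$.

Applying $R$ to eq. (11), and using spin reversal for the negative sectors, we find $\|RX\|\le CN^{4m}\sqrt\varepsilon<1/8$. So $X(2\tau_0)$ is within $1/4$ of $YY^\dagger X$, and has at most $2^K$ eigenvalues above $1/4$. The remaining eigenvalues are negligible from time $\tau$ on. Since $Y^\dagger Y$ and $Y^\dagger X(t)Y$ both equal $1+O(\varepsilon)$, the min–max principle supplies $2^K$ eigenvalues $1+O(\varepsilon)$. The projection of $Y$ onto their span is then nearly an isometry.

(c) The partition function is $2^K(1+O(\varepsilon))$. The identity term of ${\rm Tr}\,Y^\dagger X(\beta-\tau)Y$ contributes $2^K$ to it and has $W=K$. ∎

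### 3.3 Crossing probabilities and the spectrum

**Proposition 5.** *Put $\eta=CM^3\lambda$. If an even chain has $K(\Gamma_0/2)\le M$ with $\Gamma_0\ge\eta$, then for all $\Gamma\ge\Gamma_0$*
$$|f(\Gamma)-\Phi(\Gamma)|\le\eta,\qquad |\log p(\Gamma)+\Phi(\Gamma)|\le\eta .$$

*Proof.* We work first in the setting of Lemma 4. Call a diagram on $K$ strands *$k$-simple* if it is a product of odd generators that includes $e_{2k-1}$. Let $\rho_k$ be the total coefficient of the $k$-simple diagrams in $\bar A=Y^\dagger X(3\tau)Y$. For $2^\Gamma=j\tau$ we claim that
$$q\ge2^{-CM\lambda}\prod_{k=1}^m(j\rho_k)\quad(\Gamma_1\le\Gamma\le\Gamma_2),\qquad p\le2^{CM^2}\prod_{k=1}^m(j\rho_k)\quad(\Gamma\ge\Gamma_1). \tag{12}$$
By Lemma 1(b), only $\Gamma\le Cn^3$ will be needed. Negligible errors can be dropped, because $q\ge2^{-CND}$.

*Lower bound.* The free top and bottom are described by an arc state $d'$. The probability $q$ is the fraction of $\langle d'|X(j\tau)|d'\rangle$ that comes from diagrams without through-lines. With $i=j/4-1$, Lemma 4(a) gives
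$$X(j\tau)\gtrsim X(\tau)\,Y\bar A^{\,i}\,Y^\dagger X(2\tau).$$
Split the $i$ factors into $m$ groups. In group $k$, take a $k$-simple diagram from one factor and the identity from the others. This shows that $e_1e_3\cdots e_{K-1}=|d\rangle\langle d|$ has coefficient at least $\prod_k\lfloor i/m\rfloor\rho_k$ in $\bar A^{\,i}$.

The vector $Y^\dagger X(t)d'$ is a nonnegative combination of arc states. Each of these has norm $2^{m/2}$ and overlap at least 1 with $d$. Hence the overlap of $Y^\dagger X(t)d'$ with $d$ is at least $2^{-m/2}$ times its norm. By Lemma 4(b), the square of that norm is comparable to $\langle d'|X(j\tau)|d'\rangle$. This proves the lower bound.

*Upper bound: reduction to $K$ strands.* We may assume $m\ge1$. Put $z_u=\langle\Omega|u{\Uparrow}\rangle$ and $A(t)=u^\dagger X(t)v/(z_uz_v)$. The identity has coefficient $\simeq1$ in $A(t)$. If $u,v$ are drawn independently with probabilities $y_uz_u$, the mean of $A(t)$ is $Y^\dagger X(t)Y$, which is at most $\bar A$ for $t=2\tau,3\tau$. By Markov's inequality we can fix $u,v$ such that, at both times,

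* the $k$-simple diagrams have total coefficient at most $CK\rho_k$, for every $k$;
* the non-identity diagrams have total coefficient at most $CK\varepsilon$;
* $\|X(\tau)u\|/z_u$ and $\|X(\tau)v\|/z_v$ are at most $2^{CK}$.

For the last item, use Lemma 4(b) and the fact that the total coefficient of $Y^\dagger X(\tau)u/z_u$ has mean at most 2.

Now $A(2\tau)$ is close to the identity and factors through $\mathcal L$, which has dimension $2^K$. So, up to negligible errors, $\mathcal T=A(2\tau)^{-1}A(3\tau)$ is conjugate to $X(\tau)|_{\mathcal L}$. The conjugation preserves $S^z$ and has condition number at most $2^{CK}$. Therefore
$$p\lesssim|{\rm Tr}\,\Pi\mathcal T^j|\,/\,\|X(\tau)\|^j,\qquad \|\mathcal T^i\|\le2^{CK}\|X(\tau)\|^i\quad(i\le j). \tag{13}$$

*Upper bound: a product inequality.* Let $w_k$ and $w_k'$ be the white boundary segments between strands $2k-1$ and $2k$, at the bottom and the top. A diagram *breaks* $k$ if it does not connect them; call this event $F_k$. Capping all these segments turns $A(t)$ into a random-cluster measure $\mu$ for white, and changes the weights by factors of at most $2^{CK}$.

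Let $\mathcal G$ be the event that no two segments with different indices are connected. It contains the identity diagram, so $\mu(\mathcal G)\ge1/2$. The events $F_k$ and $\mathcal G$ are decreasing, and $F_k\cap\mathcal G$ consists of the $k$-simple diagrams. FKG therefore gives $\mu(F_k)\le2^{CK}\rho_k$.

Next we use a theorem of van den Berg, Häggström and Kahn [20, Theorem 2.1]. In a random-cluster model with cluster weight at least 1, conditioned on two vertex sets being disconnected, decreasing functions of their respective clusters are negatively correlated. Apply it to $\{w_k,w_k'\}$ and the set of all other segments, and call the conditioning event $\mathcal G_k\supset\mathcal G$. If $F'$ is an intersection of events $F_l$ with $l\ne k$, then FKG and this theorem give
$$\mu(F_k\cap F')\le\mu(F_k\cap F'\mid\mathcal G_k)\le\mu(F_k\mid\mathcal G_k)\,\mu(F'\mid\mathcal G_k)\le4\mu(F_k)\mu(F').$$
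By induction, the diagrams of $A(t)$ that break every index of a nonempty set $I$ have total coefficient at most $\prod_{k\in I}2^{CK}\rho_k$.

*Upper bound: the Schwarz lemma.* Put $r_k=(2^{C_2K}j\rho_k)^{-1}$, with $C_2$ large. For each $k$ with $r_k>1$, multiply every diagram of $A(2\tau)$ and $A(3\tau)$ that breaks $k$ by a complex variable $\zeta_k$. For $|\zeta_k|\le r_k$, the product inequality shows that $\mathcal T$ changes by at most $2^{-(C_2-C)K}/j$. Expanding the power and using eq. (13), we get $|{\rm Tr}\,\Pi\mathcal T(\zeta)^j|\le2^{CK}\|X(\tau)\|^j$.

The diagrams that do not break $k$ span a unital algebra. The functional ${\rm Tr}(\Pi\,\cdot)$ vanishes on this algebra, since the closure of each such diagram has a winding loop. So ${\rm Tr}\,\Pi\mathcal T(\zeta)^j$ vanishes whenever some $\zeta_k=0$. The Schwarz lemma in each variable gains a factor $\prod_k\min(1,1/r_k)$ at $\zeta=(1,\dots,1)$. This proves eq. (12).

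*Summation over scales.* On a run of quiet scales, eq. (12) and $q\le4p$ show that $f$ and $-\log p$ both equal ${\rm const}-m\Gamma+O(M^2\lambda)$. The slope $-m$ is that of $\Phi$. Beyond the run, eq. (12) and the monotonicity of $f$ confine both functions between $f(\Gamma_2)-m(\Gamma-\Gamma_2)-O(M^2\lambda)$ and $f(\Gamma_2)+2$.

Above $\Gamma_0/2$ there are at most $M$ runs and at most $CM\Lambda$ non-quiet scales. In particular some run begins before $\Gamma_0$. On the last run $m=0$, so $\Phi=0$ and both functions are $O(M^2\lambda)$. Adding up the errors proves the proposition. ∎

### 3.4 Energy landscape

Let $N$ be even. We call $[0,N+1]$ *regular with error $h$* if there are $M$, $\Gamma_0$ and an even $\ell\ge N/M$, with $\eta\le\Gamma_0\le h$ and $M\eta\le h$, such that:

* every subchain has $K(\Gamma_0/2)\le M$;
* for either colour, $|\Phi_{ac}-\Phi_{ab}-\Phi_{bc}|\le h$ at the scale $\Gamma_0$;
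* $\Phi_{ab}(\Gamma_0)\le h$ whenever $b-a\le4\ell$.

The scales below $\Gamma_0$ contribute at most $\Gamma_0$ to $|V_{ab}|$, by Lemma 1(a). With $V(x)=V_{0,2\lfloor x/2\rfloor}$, regularity therefore implies
$$V_{ab}=V(b)-V(a)+O(h). \tag{14}$$

**Proposition 6.** *In a regular interval, every black chain $(a,b)$ satisfies, for $\Gamma\ge Ch$,*
$$G[V](\Gamma+Ch)-Ch\le\Phi_{ab}(\Gamma)\le G[V](\Gamma-Ch)+Ch,$$
*where $V$ is restricted to $[a,b]$. For white chains the upper bound holds with $-V$ in place of $V$.*

*Proof.* For even $x<y$, Lemma 1(a) gives $\Phi_{xy}(\Gamma)\ge V_{xy}-\Gamma$. The lower bound then follows from Proposition 5, eq. (14) and the superadditivity of $f$.

We prove the upper bound for both colours by induction on the length, with additive error $h+4\eta(b-a)/\ell\le Ch$. The case $b-a\le4\ell$ is part of regularity. For a longer black chain put $a'=a+\ell$ and $b'=b-\ell$. If $\Phi_{ab}(\Gamma)$ exceeds either $\Phi_{a'b}(\Gamma)$ or $\Phi_{ab'}(\Gamma)$ by at most $4\eta$, the induction hypothesis applies.

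Otherwise both differences exceed $4\eta$. By Lemma 1(a) they do so at every $\Gamma'\in[\Gamma_0,\Gamma]$. At these scales $K_{ab}\ge2$, and Proposition 5 gives
$$p_{ab}\le\tfrac14\min(p_{a'b},\,p_{ab'}). \tag{15}$$
Let "in" denote the white chain $(a'+1,b'-1)$. We claim that $K_{\rm in}(\Gamma')\le K_{ab}(\Gamma')-2$ whenever $\Gamma'$ is quiet for both chains.

Suppose not. Couple the two chains by exploring the white clusters of the outer strips of the inner chain. By Lemma 4(c), $W_{\rm in}\ge W_{ab}\ge2$ with probability at least $0.8$. The two outermost black circuits of the inner chain, and the $W_{\rm in}-2$ winding loops between them, are also present in $(a,b)$. So $(a,b)$ has at most two further winding loops. It has an even number of them on each side, and hence none on one side.

Thus, say, strip $a$ is joined to a black circuit lying to the right of $a'$ with probability at least $0.4$. Condition on the leftmost circuit to the right of $a'$ and on everything to its left. The circuit then reaches strip $b$ with probability at least $p_{a'b}$. Hence $p_{ab}\ge0.4\,p_{a'b}$, which contradicts eq. (15) and proves the claim.

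At most $\eta$ scales are not quiet for both chains, and on them $K_{\rm in}\le K_{ab}+2$. Regularity gives $\Phi_{ab}(\Gamma_0)-\Phi_{\rm in}(\Gamma_0)=V(b)-V(a)+O(h)$. Summing over $\Gamma_0\le\Gamma'<\Gamma$, we obtain
$$\Phi_{ab}(\Gamma)\le\Phi_{\rm in}(\Gamma)+V(b)-V(a)-\Gamma+C'h .$$
Finally, the complement of $j$ disjoint intervals in $[a,b]$ consists of $j+1$ intervals, so
$$G[-V](\gamma)+V(b)-V(a)-\gamma\le G[V](\gamma).$$
With $\gamma=\Gamma-Ch$ and $C\ge C'$, the induction closes. ∎

### 3.5 Random parity model and other short-range disorder

We now average over the couplings (3). Constants may depend on the law of $(\bar J_i,\xi_i)$, but not on $D$. An event is *overwhelming* if it fails with probability $O(N^{-k})$ for every $k$.

Fix $\theta=1/400$, and let $\|\cdot\|_*$ be the $L^{10^4}$ norm over the disorder. Stationarity gives $[V_{0m}]_{\rm av}=0$. Put
$$\sigma_m=\frac{\|V_{0m}\|_2}{D\sqrt m},\qquad \Gamma^{(m)}=Dm^{1/2-\theta}.$$
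Let $\kappa^*_m$ be the maximum of $\kappa_{xy}(\Gamma^{(m)})$ over all pairs of equal colour in a given interval of length $m$. We prove by induction over even $m$ that
$$\|V_{0m}\|_*\le b_0D\sqrt m,\qquad s/2\le\sigma_m\le2s\quad(m\ge m_0), \tag{16}$$
$${\rm Prob}\big(\kappa_m^*>A_0Dm^{1/2+2\theta}\big)\le1/4. \tag{17}$$
The constants are chosen large in the order $(b_0,m_0)$, $N_0$, $A_0$, $N_1$, $D$.

**Initial scales.** Let $N\le N_1$. A black crossing needs an event on every odd bond. It is guaranteed by a unit time interval with an event on every odd bond and none on the even bonds. Hence
$$f_{ab}(\Gamma)=\sum_{a<i<b,\ i\ \rm odd}\log(1/J_i)+O\big(N(\Gamma+1)\big).$$
Take $M=N+1$, $\Gamma_0=2\eta$ and $\ell=2$. As $D\to\infty$ at fixed $N_1$, we have $\eta=O(\log D)$. By Proposition 5, the interval is then regular with $h=5D$, and
$$V_{0N}/D=\sum_{i=1}^N(-1)^{i+1}\xi_i+o(1).$$
The usual moment bound for bounded, exponentially mixing sums gives eq. (16) up to $N_1$. Equation (17) holds up to $N_0$ by eq. (8), if $A_0=CN_0$.

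**Two consequences of the hypotheses.** Suppose eqs. (16) and (17) hold below $N$, and let $\sqrt N\le m<N$. The following two events are overwhelming.

(α) Every interval of length $m$ in $[0,N+1]$ has $\kappa^*_m\le CA_0Dm^{1/2+2\theta}N^{\theta/4}$.

To see this, scan the interval from the left. End a piece as soon as it violates the bound in eq. (17), then skip a fixed number of bonds and start a new piece. By mixing, each further violation has conditional probability at most $1/2$. Subadditivity of $\kappa$ gives the claim.

(β) Every such interval contains chains of both colours with $K(Dm^{1/2-\theta/3})\ge2$.

Indeed, put $m'=m^{1-\theta/2}$. Since $V_{0m'}$ has mean zero, eq. (16) and the Paley–Zygmund inequality give ${\rm Prob}(\pm V_{0m'}>cD\sqrt{m'})\ge c$ for each sign. There is room for $cm^{\theta/2}$ well-separated trials, and eq. (9) applies.

**Regularity for $N>N_1$.** Take $\ell=N^{1-20\theta}$ and $\Gamma_0=\Gamma^{(2\ell)}\ge DN^{1/2-11\theta}$. For $m=N^{1-40\theta}$, statement (α) gives $\Gamma^{(m)}+\kappa_m^*\le DN^{1/2-17\theta}$. Lemma 1(b) then shows that every subchain has $K(\Gamma_0/2)\le M=CN^{40\theta}$. Thus $M\eta\le CN^{160\theta}\lambda\le\Gamma_0$.

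Apply Lemma 3 at $\Gamma_0$, using (α) at length $2\ell$ and (β) at length $\ell$. Together with eq. (8) and Proposition 5, it shows that with overwhelming probability $[0,N+1]$ is regular with error
$$h=DN^{1/2-7\theta}. \tag{18}$$

**Proof of eq. (16) for $N>N_1$.** Let $N^{1-3\theta}\le m\le N/4$. Divide $[0,N]$ into $r\le N^{3\theta}$ blocks of length $m$, separated by gaps of length $\log^2N$, and a remainder shorter than $2m$. By mixing, the blocks can be coupled, with overwhelming probability, to independent copies. Equations (9), (14) and (18) give
$$V_{0N}=\sum_{j=1}^rV^{(j)}+V_{\rm rem}+O(DN^{1/2-4\theta})\quad\text{in }\|\cdot\|_*, \tag{19}$$
where the $V^{(j)}$ are independent copies of $V_{0m}$. Consequently
$$|\sigma_N-\sigma_m|\le C\sqrt{m/N}. \tag{20}$$
Iterate eq. (20) with $m=N^{1-3\theta}$ until the length falls below $N_1$. The errors sum to $O(N_1^{-3\theta/2})$, so $s/2\le\sigma_N\le2s$. For the same $m$, Rosenthal's inequality gives
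$$\Big\|\sum_j V^{(j)}\Big\|_*\le CD\sqrt N\,\big(s+b_0r^{-1/3}\big),$$
with an absolute constant $C$. This reproduces the moment bound when $b_0$ and then $N_1$ are large.

**Proof of eq. (17) for $N>N_0$.** By eq. (16), Markov's inequality and a union bound, with probability $1-O(1/N)$
$$|V_{xy}|\le DN^{\theta/8}\sqrt{y-x}\quad\text{for all even }0\le x<y\le N. \tag{21}$$
On this event, in a regular interval, a rise or fall of $V$ that exceeds $\Gamma^{(N)}/2$ has mean slope at most $CD^2N^{\theta/4}/\Gamma^{(N)}$. Hence $G[\pm V](\Gamma^{(N)}/2)\le CDN^{1/2+5\theta/4}$. Propositions 5 and 6 give a bound of the same order for every $f_{ab}(\Gamma^{(N)})$.

Now apply Lemma 3 at $\Gamma^{(N)}$, with $\ell=N^{1-\theta}$. Its hypotheses follow from (α), (β) and the monotonicity of $\kappa$ in $\Gamma$. With probability at least $3/4$ we obtain
$$\kappa_N^*\le CDN^{1/2+5\theta/4}+CA_0DN^{1/2+7\theta/4}\le A_0DN^{1/2+2\theta}.$$
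The threshold $N_0$ needed here does not depend on $A_0\ge1$. This completes the induction.

**The constant $\sigma$.** For $m,m'\in[y,y^{1+\theta}]$, comparison with $N=y^{1+2\theta}$ in eq. (20) gives $|\sigma_m-\sigma_{m'}|\le Cy^{-\theta/2}$. These errors are summable along the sequence $y,y^{1+\theta},y^{(1+\theta)^2},\dots$. So $\sigma_m$ converges to a limit $\sigma_\infty\ge s/2$, and we set $\sigma=D\sigma_\infty\ln2$. As $D\to\infty$ we may take $N_1$ arbitrarily large, so $\sigma_\infty\to s$. This proves (iii).

**The spectrum.** Take $m=N^{1-3\theta}$. With overwhelming probability the decomposition (19) holds for all partial sums, and eq. (21) controls $V$ inside each block.

Sakhanenko's theorem [21] couples independent centred variables $X_j$ to Gaussians of the same variances. For $\nu>2$, the $\nu$-th moment of the largest difference between partial sums is at most $C_\nu\sum_j[|X_j|^\nu]_{\rm av}$. We apply it with $\nu=10^4$. With probability $1-O(1/N)$, the function $V$ is then uniformly within $CDN^{1/2-5\theta/4}$ of $D\sigma_mB$ on $[0,N]$. Proposition 6 now gives
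$$G[D\sigma_mB](\Gamma+e)-e\le\Phi_{0N}(\Gamma)\le G[D\sigma_mB](\Gamma-e)+e \tag{22}$$
for all $\Gamma>e$, where $e=CDN^{1/2-5\theta/4}$.

By eq. (6) and Brownian scaling, the rescaled convex functions $\Phi_{0N}$ converge to $\sum_k(\gamma_k-\gamma)_+$. Their slopes are integers, so their break points converge as well. Lemma 2(a) identifies the gap. Finally, $\gamma_1=\max_{x\le y}(B(y)-B(x))$ has the law of $\max_{[0,1]}|B|$ by Lévy's theorem, and this law is the right side of eq. (4). This proves (i).

**The susceptibility.** Put $\Gamma=\lfloor\log\beta\rfloor$ and $\bar\sigma=D\sigma_\infty$. By eq. (7), we must show that the mean number of winding loops per site is $(1+o(1))\bar\sigma^2/\Gamma^2$.

The slopes between successive $\gamma$-extrema of Brownian motion are independent, with mean height $2\gamma$ and mean duration $\gamma^2$ [22]. Hence on $[0,1]$, as $\gamma\to0$,
$$\big[G[B](\gamma)\big]_{\rm av}\sim\frac1{2\gamma},\qquad \big[\#\{k:\gamma_k>\gamma\}\big]_{\rm av}\sim\frac1{2\gamma^2}. \tag{23}$$

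For the lower bound, fix a $\gamma$ that is not an atom of any $\gamma_k$, and wire black strips at spacing $N=(\Gamma/\bar\sigma\gamma)^2$. Exploring their clusters gives $W\ge\sum_{\rm blocks}(W_{\rm block}-2)$. By (i), the scale $\Gamma$ is quiet for a block with probability tending to one. Lemma 4(c) then shows that $W_{\rm block}$ converges in law to $2\#\{k:\gamma_k>\gamma\}$. Apply Fatou's lemma, and then let $\gamma\to0$.

For the upper bound, choose $N$ with $\Gamma^{(N)}=\Gamma$. Divide the chain into cells of length $N$, and extend each cell to a black block by margins of length $N^{1-\theta}$. With overwhelming probability the block is regular and, by (β), each margin contains a white chain with $K(2\Gamma)\ge2$. Proposition 5 and monotonicity then give a black circuit in each margin, except with probability $O(2^{-\Gamma/2})$. If $\beta$ is not a power of 2, one first rescales the couplings by a factor in $[1/2,1]$.

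The winding loops that meet the cell lie between these two circuits. Explore the white clusters attached to the outside of the block. The circuits stop this exploration, so those loops are also loops of the isolated block. In every case at most $N$ loops meet the cell at time zero, so the exceptional events contribute $o(1)$.

Fix a small $\epsilon>0$. By eq. (7), $W_{\rm block}\le K((1-\epsilon)\Gamma)$ with overwhelming probability. Moreover
$$K\big((1-\epsilon)\Gamma\big)\le\frac{2}{\epsilon\Gamma}\Big[\Phi\big((1-2\epsilon)\Gamma\big)-\Phi\big((1-\epsilon)\Gamma\big)\Big].$$
Since $e\ll\Gamma\ll\sqrt N$, eqs. (22) and (23) bound the mean of $K((1-\epsilon)\Gamma)$ by $(1+O(\epsilon)+o(1))N\bar\sigma^2/\Gamma^2$. The event on which eq. (22) fails contributes only $O(1)$. Letting $\epsilon\to0$ proves (ii). ∎

## 4. Discussion

For sufficiently strong alternation, the random parity model has $\psi=1/2$ and an infinite dynamical exponent at every concentration $0<x<1$. The scaling collapse found numerically in ref. [9] is thus a property of the Hamiltonian itself in this regime, and for open chains its scaling function is given by eq. (4). The same holds for independent bonds with a sufficiently broad distribution of the form (3).

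The constant $\sigma$ is not universal, but it is the only one that enters. The limit law of $-\ln\Delta/\sqrt L$ has mean $\sigma\sqrt{\pi/2}$. The limit of $T\ln^2T\,\chi(T)$ is therefore the square of that mean divided by $2\pi$, a relation with no adjustable parameter.

Our threshold $\alpha_0$ depends on $x$, $J'/J$ and $J''/J$. We have not estimated it, and the proof does not reach the value $\alpha=0.6$ quoted for the compound [8,9]. It therefore does not decide which model describes the measurements. Nor do we treat spin correlations, the fixed parity model, or parities with power-law correlations. Sections 3.1–3.4 assume nothing about the distribution of the couplings, and strong disorder is used only to start the induction of Section 3.5. Starting that induction at weak disorder is the main open problem.
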